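\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cory}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\past}{\mathrm{past}}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{THE EXACT HAUSDORFF DIMENSION OF BOUNDARIES OF SELF-AFFINE TILES IN $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
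\maketitle

\begin{abstract}
We determine the Hausdorff dimension of the boundary of every integral
self-affine tile, both globally and in each open set. The expanding matrix is
arbitrary: it may be reducible, have complex eigenvalues of different moduli,
and have Jordan blocks. The answer is a variational formula involving the
rational invariant subspaces of the matrix. If every eigenvalue has a Galois
conjugate of the largest modulus $m_+$, as happens when the characteristic
polynomial is irreducible, the formula becomes $n-\ln(m/\lambda)/\ln m_+$. Here
$m$ is the number of digits and $\lambda$ is the spectral radius of a finite
transition matrix. Several examples are worked out.
\end{abstract}

\section{Introduction}

This paper is about the boundaries of the following sets.

\begin{defn}
A \emph{tile pair} $(M,R)$ consists of an $n\times n$ integer matrix $M$ whose
eigenvalues have modulus greater than one, and a set $R\subset\Z^n$ of
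$m=|\det M|$ digits, such that the nonempty compact set $\Lambda$ with
$M\Lambda=\Lambda+R$ has nonempty interior. The pair is \emph{standard} if $R$
represents all classes of $\Z^n/M\Z^n$.
\end{defn}

For standard digit sets the condition on the interior is automatic \cite{Ba}.
So both the regular and the exceptional standard pairs of \cite{LW,Ve} are tile
pairs. We write $\delta\Lambda$ for the boundary of $\Lambda$. For a word
$w=r_1\cdots r_k$ and a sequence $d=(d_j)_{j\ge1}$ of digits, put
\[
A(w)=\sum_{j=1}^kM^{k-j}r_j,\qquad \Lambda_w=M^{-k}(\Lambda+A(w)),\qquad
x(d)=\sum_{j\ge1}M^{-j}d_j .
\]
Let $R_k=\{A(w):|w|=k\}$. Comparing volumes in $M^k\Lambda=\Lambda+R_k$ shows
that $A$ is injective on words of length $k$. For an open set $V$ meeting
$\delta\Lambda$, let
\[
\lambda_V=\sup_{\Lambda_w\subset V}\ \limsup_{k\to\infty}
\big(\card\{u:|u|=k,\ \Lambda_{wu}\cap\delta\Lambda\ne\emptyset\}\big)^{1/k},
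\qquad \lambda=\lambda_{\R^n}.
\]
These numbers are spectral radii of finite matrices (section \ref{s:boundary}).
For regular standard pairs, $\lambda$ is the leading special eigenvalue of the
transition matrix of \cite{Ve}. Let $m_-=m_1<\dots<m_s=m_+$ be the distinct
moduli of the eigenvalues of $M$. Our starting point is the main theorem of
Veerman \cite{Ve}, which also has a local version.

\begin{theo}[Veerman]\label{t:veerman}
For a regular standard pair,
\[
n-\frac{\ln(m/\lambda)}{\ln m_-}\le\Hdim\delta\Lambda\le\frac{\ln\lambda}{\ln m_-}.
\]
\end{theo}

The two bounds agree only if $m_-=m_+$. We find the exact value in all cases.
Some notation is needed first. After passing to a power of $M$, which does not
change $\Lambda$ (lemma \ref{l:power}), we may assume:
\[
\text{no quotient of two distinct eigenvalues of $M$ is a root of unity.}\tag{N}
\]
Put $\chi_i=\ln m_i$ and $\omega_i=1/\chi_i-1/\chi_{i+1}$, where
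$1/\chi_{s+1}=0$. Let $E_i\subset\R^n$ be the real generalized eigenspace of the
eigenvalues of modulus $m_i$. Let $\cW$ be the set of $M$-invariant subspaces of
$\R^n$ that are spanned by integer vectors, including $0$ and $\R^n$. For
$W\in\cW$ and a shift-invariant probability measure $\mu$ on digit sequences, put
\[
\ell_i(W)=\sum_{j\le i}\chi_j\dim(W\cap E_j),\qquad
h_W(\mu)=\lim_{N\to\infty}\frac1N H\big(A(d_1\cdots d_N)\bmod W\big),
\]
where $H$ is Shannon entropy. For $W=0$ this is the usual entropy $h(\mu)$. Define
\begin{equation}\label{e:Phi}
\Phi(\mu)=\omega_sh(\mu)+\sum_{i=1}^{s-1}\omega_i\inf_{W\in\cW}
\big(h_W(\mu)+\ell_i(W)\big).
\end{equation}

The set $\Omega=\{d:x(d)\in\delta\Lambda\}$ is a subshift. In section
\ref{s:boundary} we describe it by a finite graph $\cG$ whose edges are labelled
by digits, and we say which strongly connected components of $\cG$ are
\emph{seen} in a given open set. For a component $\cC$, let $\Omega_\cC$ be the
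set of labels of its infinite paths, and let $D(\cC)$ be the maximum of $\Phi$
over the invariant measures on $\Omega_\cC$. Our main result is the following.

\begin{theo}\label{t:main}
Let $(M,R)$ be a tile pair, normalized to satisfy {\rm(N)}.\\
1) We have
\[
\Hdim\delta\Lambda=\max\{\Phi(\mu):\mu\text{ ergodic on }\Omega\}.
\]
The image under $x$ of any maximizing measure has this dimension.\\
2) For every open set $V$ meeting $\delta\Lambda$,
\[
\Hdim(\delta\Lambda\cap V)=\max\{D(\cC):\cC\text{ is seen in }V\}.
\]
\end{theo}

For a large class of matrices the measures disappear from the answer.

\begin{cory}\label{c:closed}
Let $(M,R)$ be a tile pair. Suppose that every irreducible factor over
$\mathbb Q$ of the characteristic polynomial of $M$ has a root of modulus $m_+$.\\
1) The Hausdorff and box dimensions of $\delta\Lambda$ both equal
\[
n-\frac{\ln(m/\lambda)}{\ln m_+}.
\]
2) For every open set $V$ meeting $\delta\Lambda$,
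$\ \Hdim(\delta\Lambda\cap V)=n-\ln(m/\lambda_V)/\ln m_+$.
\end{cory}

The hypothesis holds if $m_-=m_+$, and also if the characteristic polynomial is
a power of an irreducible one. It cannot be dropped (example \ref{x:product}).

In general, $D(\cC)$ also has a description by finite counts.

\begin{defn}
A \emph{weighted flag} $F$ is a chain
$0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_p=\R^n$ in $\cW$ together with
numbers $0=\tau_0<\tau_1<\dots<\tau_p$. We put $a_j=\tau_{j+1}-\tau_j$ and
\[
c(F)=\sum_{j=1}^p\sum_\alpha\max\{0,1-\tau_j\ln|\alpha|\},\qquad
G_k(F)=\max_w\sum_{j=0}^{p-1}a_jH(A(w)\bmod W_j).
\]
Here $\alpha$ runs over the eigenvalues of $M$ on $W_j/W_{j-1}$, with
multiplicity, and $w$ runs over the random words with values in the set $\cL_k$
of labels of paths of length $k$ in $\cC$.
\end{defn}

\begin{theo}\label{t:graph}
Let $(M,R)$ be a tile pair satisfying {\rm(N)}. Let $\cC$ be any finite strongly
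connected graph with at least one edge, labelled by digits. Then
\[
\Hdim x(\Omega_\cC)=D(\cC)=\min_F\Big(c(F)+\lim_{k\to\infty}\frac{G_k(F)}k\Big).
\]
Exactly one invariant measure on $\Omega_\cC$ maximizes $\Phi$. It is ergodic,
and it is the only ergodic measure whose image has dimension $D(\cC)$.
\end{theo}

Let us compare this with earlier work. Boundaries of self-similar tiles were also
treated by Strichartz and Wang \cite{SW} and by Duvall, Keesling and Vince
\cite{DKV}. Descriptions by finite graphs go back to \cite{GH,SW,HLR}. For
diagonal integer matrices, theorem \ref{t:graph} is the variational formula of
Kenyon and Peres \cite{KP}, who extended McMullen's work \cite{McM}, and the
uniqueness in that case is due to Feng \cite{Fe1}. In those cases one projects
along rational subspaces. The difficulty for general $M$ is that the relevant
directions are irrational, so that the projected pieces overlap heavily.

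Overlaps of this kind were first handled by Hochman \cite{Ho1,Ho2}. Rapaport
\cite{Ra1,Ra2} computed the dimension for real diagonal systems with distinct
contraction rates and no exact overlaps in any coordinate. His theorem applies to
subsystems of $\delta\Lambda$ when the characteristic polynomial is irreducible
with real roots of distinct moduli, and we regard that case of corollary
\ref{c:closed} as essentially known. It does not cover complex eigenvalues,
repeated moduli or exact overlaps in the projections. The results of Li, Pan and
Zhang \cite{LPZ} in $\R^n$ need a transversality of Oseledets spaces that fails
when there is only one matrix. Finally, a preprint of Kirat \cite{Ki} states that
the dimension of an integral self-affine set is the limit of the dimensions of a
sequence of perturbed sets, and that an ergodic measure of full dimension exists.
Our formulas are of a different kind, and we do not use that work.

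The paper is arranged as follows. Section \ref{s:boundary} constructs the graph.
Section \ref{s:count} finds an optimal flag and studies the maximizing measure.
The upper bound is proved in section \ref{s:upper}. Section \ref{s:proj} is the
core: it shows that the entropy of an irrational projection is governed by
rational subspaces. The lower bound follows in section \ref{s:lower}, and section
\ref{s:examples} contains examples. Apart from classical facts, the proofs of
the theorems rely on one outside result, Feng's Ledrappier--Young formula
(theorem \ref{t:feng}).

We end the introduction with the reduction to (N).

\begin{lem}\label{l:power}
The pair $(M^k,R_k)$ has the same tile as $(M,R)$, and it satisfies {\rm(N)} for
some $k$. If $M$ satisfies {\rm(N)}, all its powers have the same invariant
subspaces.
\end{lem}

\begin{proof}
Take $k$ divisible by the order of every root of unity that is a quotient of
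eigenvalues. Under (N), the map $z\mapsto z^k$ is injective on the spectrum and
has nonzero derivative there. Hence $M$ is a polynomial in $M^k$.
\end{proof}

Passing to $M^k$ raises $m$, $m_+$ and $\lambda_V$ to the power $k$. It therefore
changes neither the hypothesis nor the conclusion of corollary \ref{c:closed}.

\section{Construction of the Boundary}\label{s:boundary}

Let $S=(\Lambda-\Lambda)\cap\Z^n$. The \emph{type} of a word $w$ of length $k$ is
the set $N(w)=S\cap(R_k-A(w))$. The empty word has type $\{0\}$.

\begin{lem}\label{l:type}
We have $N(wr)=S\cap(MN(w)+R-r)$. Whether $\Lambda_w$ meets $\delta\Lambda$
depends only on $N(w)$.
\end{lem}

\begin{proof}
We have $R_{k+1}-A(wr)=M(R_k-A(w))+R-r$. Suppose that $z'\in\Z^n$ and that
$Mz'+r'-r=y-y'$ with $y,y'\in\Lambda$. Then $z'=M^{-1}(y+r)-M^{-1}(y'+r')$ lies
in $S$. This gives the first statement.

The map $y\mapsto M^ky-A(w)$ takes $\Lambda_w$ to $\Lambda$, and it takes
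$\Lambda$ to $\Lambda+R_k-A(w)$. In a neighborhood of $\Lambda$ the last set
coincides with $\Lambda+N(w)$. So $\Lambda_w$ meets $\delta\Lambda$ exactly when
$\Lambda$ meets the boundary of $\Lambda+N(w)$.
\end{proof}

The vertices of $\cG$ are the types of the words $w$ for which $\Lambda_w$ meets
$\delta\Lambda$. There is an edge labelled $r$ from $N(w)$ to $N(wr)$ whenever
both are vertices. A \emph{component} is a strongly connected component with at
least one edge. It is \emph{seen} in $V$ if it contains $N(w)$ for some $w$ with
$\Lambda_w\subset V$. Let $\lambda_\cC$ be the spectral radius of the adjacency
matrix of $\cC$. Edges leaving a vertex have distinct labels, so $\Omega_\cC$ has
topological entropy $\ln\lambda_\cC$.

\begin{prop}\label{p:pieces}
1) $\Omega$ is a subshift containing every $\Omega_\cC$. Each ergodic measure on
$\Omega$ is carried by some $\Omega_\cC$.\\
2) $\Hdim(\delta\Lambda\cap V)=\max_\cC\Hdim x(\Omega_\cC)$ and
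$\lambda_V=\max_\cC\lambda_\cC$, where $\cC$ runs over the components seen in $V$.
\end{prop}

\begin{proof}
Since $\delta\Lambda$ is closed, $\Omega$ is the set of labels of infinite paths
starting at $\{0\}$. Let $\sigma$ be the shift. If $x(\sigma d)$ is an interior
point of $\Lambda$, so is $x(d)=M^{-1}(d_1+x(\sigma d))$. Thus
$\sigma\Omega\subset\Omega$. Every vertex can be reached from $\{0\}$, so
$\Omega_\cC\subset\Omega$. Every infinite path eventually stays in one component.
So an invariant measure on $\Omega$ charges some $\sigma^{-k}\Omega_\cC$, hence
$\Omega_\cC$, and an ergodic one is carried by it.

For the same reason, $\delta\Lambda\cap V$ is covered by countably many affine
copies of sets $x(\Omega_\cC)$ with $\cC$ seen in $V$. Conversely, let $\cC$ be
seen in $V$. By extending the word $w$ we reach any vertex of $\cC$, so
$\delta\Lambda\cap V$ contains an affine copy of the part of $x(\Omega_\cC)$
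coded by paths from that vertex. Finally, the words $u$ in the definition of
$\lambda_V$ correspond to the paths from $N(w)$. Their growth rate is the largest
$\lambda_\cC$ accessible from $N(w)$, and these components are seen in $V$.
\end{proof}

For lattice tiles, $\lambda$ can be read from the transition matrix
\[
T_{ij}=\card\{(r,r')\in R^2:i=Mj+r-r'\},\qquad i,j\in\Z^n,
\]
of \cite{GH,Ve}. The next lemma is known (see \cite{SW,DKV}).

\begin{lem}\label{l:T}
Let $(M,R)$ be standard and let $\Lambda$ tile by $\Z^n$. Let
$\cE\subset\Z^n\setminus\{0\}$ be a finite symmetric generating set such that
$i\in\cE$, $j\ne0$ and $T_{ij}>0$ imply $j\in\cE$. Then $\lambda$ is the spectral
radius of $(T_{ij})_{i,j\in\cE}$. One may take $\cE=S\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $b_k$ be the number of pairs $(a,e)\in R_k\times\cE$ with $a+e\notin R_k$.
Each $a+e$ is uniquely of the form $a'+M^kj$ with $a'\in R_k$. Since $T_{0j}=0$
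for $j\ne0$, the number $b_k$ is the sum of the entries of the $k$-th power of
$(T_{ij})_{i,j\in\cE}$. A change of generating set changes $b_k$ by a bounded
factor. The set $S\setminus\{0\}$ generates $\Z^n$ because $\R^n$ is connected,
and it has the required property by the proof of lemma \ref{l:type}. As the
translates of $\Lambda$ tile and $\Lambda$ is the closure of its interior,
$\Lambda_w$ meets $\delta\Lambda$ exactly when $N(w)\ne S$. So the number of such
words of length $k$ is comparable to $b_k$.
\end{proof}

\section{The Counting Entropies}\label{s:count}

From now on we assume (N), and $\cC$ is a graph as in theorem \ref{t:graph}. We
write $D=D(\cC)$ and $H_W(w)=H(A(w)\bmod W)$. An invariant measure is regarded as
the law of a two-sided stationary sequence $(d_j)$, with past $(d_j)_{j\le0}$.

The sequence $H_W(d_1\cdots d_N)$ is subadditive, so
\begin{equation}\label{e:sub}
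H_W(d_1\cdots d_N)\ge Nh_W(\mu).
\end{equation}
It follows as usual that $h_W$ is affine and upper semicontinuous in $\mu$. Hence
$\Phi$ is upper semicontinuous and attains its maximum. The class of a vector
modulo $W\cap W'$ is equivalent to its pair of classes modulo $W$ and $W'$, and
each of these determines its class modulo $W+W'$. Therefore
\begin{equation}\label{e:submod}
h_{W\cap W'}+h_{W+W'}\le h_W+h_{W'} .
\end{equation}
For a weighted flag $F$ put
\[
G_F(\mu)=\sum_{j<p}a_jh_{W_j}(\mu),\qquad P(F)=\max_\mu G_F(\mu),
\]
where $\mu$ runs over the invariant measures on $\Omega_\cC$.

The set $\cW$ may be infinite, and the minimizing subspaces in (\ref{e:Phi})
depend on $\mu$. Nevertheless one flag suffices. The proof uses the uncrossing
method of submodular optimization.

\begin{prop}\label{p:flag}
There is a weighted flag $F$ with $\Phi\le c(F)+G_F$ and $c(F)+P(F)=D$. In
particular, every maximizer of $\Phi$ maximizes $G_F$.
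\end{prop}

\begin{proof}
Let $\Xi$ be the set of finitely supported functions $\xi\ge0$ on
$\{1,\dots,s\}\times\cW$ with $\sum_W\xi(i,W)=\omega_i$ for all $i$ and
$\xi(s,0)=\omega_s$. Put
\[
\Phi_\xi(\mu)=\sum_{i,W}\xi(i,W)\big(h_W(\mu)+\ell_i(W)\big),\qquad
\Pi(\xi)=\max_\mu\Phi_\xi(\mu).
\]
Then $\Phi=\inf_\xi\Phi_\xi$. The function $\Phi_\xi(\mu)$ is affine in each
variable and upper semicontinuous in $\mu$, which ranges over a compact convex
set. By the minimax theorem \cite{Fan}, $\inf\Pi=D$.

Regard $\chi_1\xi$ as a probability distribution. Draw $(i,W)$ and $(i',W')$
independently from it, and name them so that $i\ge i'$. Replace them by
$(i,W\cap W')$ and $(i',W+W')$, and keep one of the two at random. This defines
$\xi^\sharp\in\Xi$. Since $M$ has the same eigenvalues on $(W+W')/W'$ as on
$W/(W\cap W')$,
\begin{equation}\label{e:ell}
\ell_i(W\cap W')+\ell_{i'}(W+W')\le\ell_i(W)+\ell_{i'}(W').
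\end{equation}
With (\ref{e:submod}) this gives $\Pi(\xi^\sharp)\le\Pi(\xi)$. Let $Q(\xi)$ be
the mean of $(\dim W)^2$. The replacement increases the sum of the two squared
dimensions by $2\dim(W/W\cap W')\dim(W'/W\cap W')$. So $Q(\xi^\sharp)-Q(\xi)$ is
at least the probability that neither of $W,W'$ contains the other.

Among all sequences $\xi^k$ with $\Pi(\xi^k)\to D$, choose one for which
$Q(\xi^k)$ has the largest possible limit. As $\Pi$ is convex, the midpoints
$(\xi^k+\xi^l)/2$ have the same two limits as $k,l\to\infty$. Applying $\sharp$ to
them, we see that independent samples from $\xi^k$ and $\xi^l$ are nested with
probability tending to one. This includes the case $k=l$.

Pass to a subsequence on which the law of $(i,\dim W)$ converges. Nested
subspaces of equal dimension coincide. So in each dimension with positive
limiting mass, that mass concentrates on a single subspace, which is the same for
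all large $k$. These subspaces form a chain. Thus $\xi^k$ converges in $\ell^1$
to some $\xi\in\Xi$ carried by a chain. Since $h_W+\ell_i(W)\le2\ln m$, we have
$\Pi(\xi)=D$.

Among the minimizers of $\Pi$ carried by this chain, take one that minimizes
$\sum\xi(i,W)\,i\dim W$. It cannot charge both $(i,W)$ and $(i',W')$ with $i>i'$
and $W\supsetneq W'$. Otherwise we could move a little mass to $(i,W')$ and
$(i',W)$, which lowers the sum and by (\ref{e:ell}) does not raise $\Pi$.

Now cut each interval $[1/\chi_{i+1},1/\chi_i)$ into consecutive pieces of
lengths $\xi(i,W)$, in increasing order of $W$, and let $W(\tau)=W$ on the
corresponding piece. Put $W(\tau)=\R^n$ for $\tau\ge1/\chi_1$. This step function
is increasing and is $0$ near $\tau=0$. Its values and its jump times form a
weighted flag $F$. An eigenvalue $\alpha$ of $M$ on $W_j/W_{j-1}$ contributes
$\ln|\alpha|$ to the $\ell$-term precisely for $\tau_j\le\tau<1/\ln|\alpha|$.
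Hence $\Phi_\xi=c(F)+G_F$.
\end{proof}

\begin{lem}\label{l:join}
Given $W\in\cW$ and $b\ge0$, there is $C$ with the following property. Let $u,v$
be independent random words of fixed lengths, and let $c_0,c_1,c_2$ be arbitrary
random words of length at most $b$. Then
\[
H_W(c_0uc_1vc_2)\ge H_W(u)+H_W(v)-C .
\]
\end{lem}

\begin{proof}
The triple $(c_0,c_1,c_2)$ takes boundedly many values. Given its value, the
class of $A(c_0uc_1vc_2)$ determines $A(u)+M^{-|c_1|-|v|}A(v)$ modulo $W$. The
second summand is bounded, and the image of $\Z^n$ in $\R^n/W$ is discrete. So
the classes of $A(u)$ and $A(v)$ are determined up to boundedly many choices.
\end{proof}

\begin{lem}\label{l:Gk}
For every weighted flag $F$ there is $C$ such that
$kP(F)\le G_k(F)\le kP(F)+C$ for all $k$.
\end{lem}

\begin{proof}
The first inequality follows from (\ref{e:sub}). Fix a vertex of $\cC$. There is
$b$ such that, for each $k$, all words of $\cL_k$ extend on both sides to labels
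of closed paths at this vertex with a common length $k'\le k+b$. Given a random
word $w\in\cL_k$, concatenate independent copies of its extension and average
over the $k'$ shifts. This gives an invariant measure $\mu$ on $\Omega_\cC$.
Apply lemma \ref{l:join} to the extension, and then to each concatenation. We get
$k'h_{W_j}(\mu)\ge H_{W_j}(w)-C$. Multiply by $a_j$ and sum.
\end{proof}

The next result is in the spirit of \cite{Bo,Fe1}. We write $I$ for mutual
information.

\begin{prop}\label{p:unique}
For every weighted flag $F$, the function $G_F$ has a unique maximizer. It is
ergodic, and it satisfies $I(\past;(d_j)_{j\ge1})<\infty$.
\end{prop}

\begin{proof}
Let $\mu$ be a maximizer. By (\ref{e:sub}) and lemma \ref{l:Gk},
\[
a_0I(\past;d_1\cdots d_k)=a_0\big(H(d_1\cdots d_k)-kh(\mu)\big)\le C
\]
for all $k$. This is the last statement.

The maximizers form a compact face of the set of invariant measures, so it
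suffices to exclude two distinct ergodic maximizers $\mu,\mu'$. Fix $t$, and let
$J$ be uniform on $\{1,\dots,t\}$. Given $J$, let $u$ be a $\mu$-random word of
length $Jk$ and $v$ an independent $\mu'$-random word of length $(t+1-J)k$. Let
$b$ be the number of vertices. Choose $c_1,c_2$ with $|c_1|+|c_2|=b$ so that
$w=uc_1vc_2$ labels a path.

Some word has different frequencies under $\mu$ and $\mu'$. By the ergodic
theorem, $J$ can be read from $w$ with probability tending to one as
$k\to\infty$. So $I(J;w)\to\ln t$. Since $W_0=0$, lemma \ref{l:join} and
(\ref{e:sub}) give
\begin{align*}
\sum_ja_jH_{W_j}(w)&\ge\sum_ja_jH(A(w)\bmod W_j\mid J)+a_0I(J;w)\\
&\ge(t+1)kP(F)-C+a_0I(J;w),
\end{align*}
with $C$ independent of $t$ and $k$. For large $t$ and then large $k$, this
contradicts lemma \ref{l:Gk}.
\end{proof}

\section{The Upper Bound for the Dimension}\label{s:upper}

We adapt the covering argument of McMullen \cite{McM} and Kenyon and Peres
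\cite{KP} to a flag of rational subspaces.

\begin{prop}\label{p:upper}
For every weighted flag $F$, $\ \Hdim x(\Omega_\cC)\le c(F)+P(F)$.
\end{prop}

\begin{proof}
Fix $k$, write $G=G_k(F)$, and let $\theta$ be a law on $\cL_k$ attaining $G$.
Let $\theta_j(w)$ be the $\theta$-mass of the words $u$ with
$A(u)\equiv A(w)\bmod W_j$. Since $a_0>0$ and $W_0=0$, the law $\theta$ charges
every word. By Lagrange's condition, $-\sum_ja_j\ln\theta_j(w)$ does not depend
on $w$. Its mean is $G$, so
\begin{equation}\label{e:lagrange}
-\sum_{j<p}a_j\ln\theta_j(w)=G\qquad(w\in\cL_k).
\end{equation}
Cut $d\in\Omega_\cC$ into words $w_1,w_2,\dots$ of length $k$. For real $t\ge0$ put
\[
u_j(t)=-\sum_{1\le l\le t}\ln\theta_j(w_l),\qquad
\psi(t)=\sum_{j<p}\big(u_j(\tau_{j+1}t)-u_j(\tau_jt)\big).
\]
Since $u_j(t)=O(t)$, for fixed $\tau\ge0$ we have
$\int_1^Ku_j(\tau t)t^{-2}dt=\tau\int_1^Ku_j(t)t^{-2}dt+O(1)$ as $K\to\infty$.
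By (\ref{e:lagrange}), $\int_1^K\psi(t)t^{-2}dt=G\ln K+O(1)$. Also
$\psi(t)-\psi(\fl t)$ is bounded. So for each $\epsilon>0$ there are infinitely
many integers $t$ with $\psi(t)\le(G+\epsilon)t$.

A \emph{box} of level $t$ is obtained by prescribing $A(w_l)\bmod W_j$ for all
$j<p$ and all $l$ with $\tau_jt<l\le\tau_{j+1}t$. The number $e^{-\psi(t)}$ is
constant on each box, and these numbers add up to at most one. Hence at most
$e^{(G+\epsilon)t}$ boxes of level $t$ have $\psi(t)\le(G+\epsilon)t$, and every
$d$ lies in infinitely many such boxes.

If $d$ and $d'$ lie in the same box of level $t$, then
\[
x(d)-x(d')=\sum_{j=1}^pM^{-k\fl{\tau_jt}}y_j
\]
with $y_j\in W_j$ bounded independently of $t$. In each $E_i$ choose a basis
adapted to the chain $W_j\cap E_i$. Consider a basis vector of $E_i$ that first
appears in $W_j$. Only the terms of index at least $j$ contribute to its
coordinate. By the Jordan form, that coordinate is $O(t^nm_i^{-k\tau_jt})$. So
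the image of the box is covered by $O(t^{n^2}e^{ktc(F)})$ cubes of side $e^{-kt}$.

Summing over large $t$, we find that the $\beta$-dimensional Hausdorff measure of
$x(\Omega_\cC)$ vanishes for $\beta>c(F)+(G+\epsilon)/k$. Let $k\to\infty$ and
use lemma \ref{l:Gk}.
\end{proof}

\section{The Entropy of Projections}\label{s:proj}

In this section $(d_j)$ is a stationary sequence with values in any finite subset
of $\Z^n$, and $A_N=A(d_1\cdots d_N)$. Let $U$ be a real $M$-invariant subspace,
not necessarily rational. Let $\pi:\R^n\to\R^n/U$ be the projection, $L$ the map
induced by $M$, and $X=\pi x(d)$. Give $\R^n/U$ an inner product with
$\|L^{-1}\|<1$.

We write $\fl Y$ for the coordinatewise integer part of a random vector $Y$ in an
orthonormal basis, and $\Var Y$ for the trace of its covariance. The letter $Z$
denotes a standard Gaussian vector independent of everything else. We use three
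standard facts.
\begin{itemize}
\item[(E1)] $H(\fl Y)=I(Y;Y+Z)+O(1)$. The entropy $H(\fl Y)$ changes by $O(1)$
under a translation, a fixed change of coordinates, or the addition of a random
vector with bounded second moment.
\item[(E2)] $I(Y;Y+Z)\le\frac12\Var Y$.
\item[(E3)] Applying $L^{-1}$ to $LY+Z$ and adding a suitable independent
Gaussian produces $Y+Z'$, with $Z'$ again standard and independent of $Y$.
\end{itemize}

\begin{lem}\label{l:g}
The limit $g_U=\lim\frac1NH(\fl{\pi A_N})$ exists and equals $I(d_1;X\mid\past)$.
The increments of $I_N=I(X;L^NX+Z\mid\past)$ increase to $g_U$.
\end{lem}

\begin{proof}
By the chain rule and stationarity,
\[
I_{N+1}-I_N=I(d_1;L^{N+1}X+Z\mid\past).
\]
By (E3) this increases with $N$, and it is at most $I(d_1;X\mid\past)$. It tends
to this bound, because $X+L^{-N}Z\to X$ and mutual information is lower
semicontinuous. The vector $L^NX-\pi A_N$ is bounded, and
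$I(d_1\cdots d_N;\past)=o(N)$. So $H(\fl{\pi A_N})=I_N+o(N)$ by (E1).
\end{proof}

Put $U_i=\bigoplus_{j>i}E_j$ and $g_i=g_{U_i}$. Note that $g_s=h_0$.

\begin{lem}\label{l:easy}
For all $i$ and all $W\in\cW$, $\ g_i\le h_W+\ell_i(W)$.
\end{lem}

\begin{proof}
Take $U=U_i$. Given $A_N\bmod W$, the vector $\pi A_N$ lies in a translate of
$L^N$ applied to a fixed ball of $\pi W$. The determinant of $L$ on $\pi W$ has
modulus $e^{\ell_i(W)}$ and $L$ expands. So this set meets $O(e^{N\ell_i(W)})$
unit cubes.
\end{proof}

We will show that this bound is sharp for independent digits. The dichotomy in
the next proposition, between filling a subspace and gaining entropy, is
Hochman's idea \cite{Ho1,Ho2}. Following the scales of the linear map is as in
\cite{Ra1}, and summing local variances over scales is as in \cite{Va,KK}. We
detect the filled subspace by asymptotic translation invariance, so that no
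conformality or diagonal form is needed.

\begin{prop}\label{p:dich}
Let the $d_j$ be independent and let $U\ne\R^n$. At least one of the following
holds.\\
a) There is an invariant subspace $U'\supsetneq U$ with
$g_U\ge g_{U'}+\ln|\det M|_{U'/U}|$.\\
b) For every fixed positive integer $K$,
$\ H(\fl{L^{KN}\pi A_N})\le Ng_U+o(N)$.
\end{prop}

\begin{proof}
Write $g=g_U$, and let $X'$ be an independent copy of $X$. Then $\pi A_N+X'$ has
the law of $L^NX$. Let $\rho_N$ be the density of $L^NX+Z$. As $\rho_{N+1}$ is a
convolution of $\rho_N$ with a probability measure, the limit
\[
\varphi(v)=\lim_{N\to\infty}\|\rho_N-\rho_N(\cdot-v)\|_1
\]
is a decreasing one. The function $\varphi$ is even and subadditive, and
$\varphi(v)\le|v|$ because of the Gaussian factor. By (E3),
$\varphi(L^{-1}v)\le\varphi(v)$. Thus $\{\varphi=0\}$ is a closed subgroup which
$L^{-1}$ maps into itself.

\medskip\noindent
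\emph{Case 1: the subgroup is not trivial.} It is not discrete, since $L^{-1}$
contracts. Its identity component is a nonzero invariant subspace $\Gamma=U'/U$.
We prove a). Let $\kappa$ be the orthogonal projection with kernel $\Gamma$, and
use a basis adapted to $\Gamma$. Fix $t$, take $N\ge t$, and put $Y=L^NX+Z$. Then
\begin{equation}\label{e:split}
H(\fl Y\mid\fl{L^{-t}Y})=H(\fl{\kappa Y}\mid\fl{L^{-t}Y})+\Psi(Y),
\end{equation}
where $\Psi(Y)=H(\fl Y\mid\fl{\kappa Y},\fl{L^{-t}Y})$. In the following
estimates, $O(1)$ is uniform in $t$ and $N$.

The value of $\fl Y$ determines $\fl{L^{-t}Y}$ up to $O(1)$ choices. So the left
side of (\ref{e:split}) is $I_N-I_{N-t}+O(1)$, which is at most $tg+O(1)$.

In law, $Y=B+L^tX'+Z$ with $B=L^t\pi A_{N-t}$. Conditioning on $B$, the first
term on the right of (\ref{e:split}) is at least
\[
H(\fl{\kappa Y}\mid B)-H(\fl{L^{-t}Y}\mid B)=H(\fl{\kappa L^tX'})+O(1)
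=tg_{U'}+o(t).
\]

Let $\zeta$ be independent of $Y$ and uniform on the image under $L^t$ of the
unit ball of $\Gamma$. Then $\kappa(Y+\zeta)=\kappa Y$, and conditioning on $Y$
gives
\[
\Psi(Y+\zeta)\ge H(\fl{Y+\zeta}\mid Y)-H(\fl{L^{-t}(Y+\zeta)}\mid Y)
\ge t\ln|\det L|_\Gamma|-O(1).
\]
Since $\varphi$ vanishes on $\Gamma$, the total variation distance between the
laws of $Y$ and $Y+\zeta$ tends to zero as $N\to\infty$. For fixed $t$, each
value of $\fl{L^{-t}Y}$ allows only boundedly many values of $\fl Y$. So $\Psi$
is uniformly continuous in total variation, and $\Psi(Y)-\Psi(Y+\zeta)\to0$.
Let $N\to\infty$ in (\ref{e:split}), divide by $t$, and let $t\to\infty$. This
gives a).

\medskip\noindent
\emph{Case 2: $\varphi$ vanishes only at $0$.} We prove b). Let $e$ be the
diameter of the unit cube. If $0<|v|\le e$, some multiple $kv$ has length in
$[e,2e]$, and $\varphi(v)\ge\varphi(kv)/k$. By compactness there is $c>0$ with
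\begin{equation}\label{e:phi}
\|\rho_j-\rho_j(\cdot-v)\|_1^2\ge\varphi(v)^2\ge4c|v|^2
\qquad(|v|\le e,\ j\ge0).
\end{equation}
Put $B=\pi A_N$ and $Y_j=L^j(B+X')+Z_j$ with standard Gaussians $Z_j$. By (E3),
we may arrange that $Y_j$ is obtained from $Y_{j+1}$ by applying $L^{-1}$ and
adding independent noise. By the chain rule,
\[
\Delta_j:=I(B;Y_j)=I_{N+j}-I_j .
\]
By lemma \ref{l:g}, the $\Delta_j$ increase with $j$, and
\begin{equation}\label{e:budget}
Ng-o(N)=\Delta_0\le\Delta_j\le Ng .
\end{equation}

Let $v_j$ be the mean of the conditional variance of $L^jB$ given $\fl{L^jB}$.
Fix $t\ge1$ with $\|L^{-1}\|^{2t}\le c$, and put $Q=\fl{L^{j+t}B}$. As $Q$ is a
function of $B$,
\begin{align*}
\Delta_{j+t}-\Delta_j=I(B;Y_{j+t}\mid Y_j)&\ge I(B;Y_{j+t}\mid Y_j,Q)\\
&=I(B;Y_{j+t}\mid Q)-I(B;Y_j\mid Q).
\end{align*}
Given $B$, the density of $Y_{j+t}$ is $\rho_{j+t}(\cdot-L^{j+t}B)$. Let $B'$ be
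a copy of $B$ that is conditionally independent of it given $Q$. Pinsker's
inequality, the triangle inequality and (\ref{e:phi}) give
\[
I(B;Y_{j+t}\mid Q)\ge\tfrac18\,\mathbb E\,
\|\rho_{j+t}(\cdot-L^{j+t}B)-\rho_{j+t}(\cdot-L^{j+t}B')\|_1^2\ge c\,v_{j+t}.
\]
On the other hand, by (E2),
\[
I(B;Y_j\mid Q)\le I(B;L^jB+Z\mid Q)\le\tfrac12\|L^{-1}\|^{2t}v_{j+t}
\le\tfrac c2\,v_{j+t}.
\]
So $\frac c2v_{j+t}\le\Delta_{j+t}-\Delta_j$. Summing over $j\ge0$ and using
(\ref{e:budget}), we obtain $\sum_{j\ge t}v_j=o(N)$.

Now fix $l\ge1$. By (E1) and (E2),
\[
H(\fl{L^{j+l}B}\mid\fl{L^jB})\le C+\tfrac12\|L^l\|^2v_j ,
\]
where $C$ depends only on the dimension. Sum this over $j=t,t+l,t+2l,\dots$ below
$KN$. Since $H(\fl{L^tB})=Ng+o(N)$, we get
\[
H(\fl{L^{KN}B})\le Ng+CKN/l+o(N).
\]
As $l$ is arbitrary, b) follows.
\end{proof}

The subspaces produced by a) need not be rational or even algebraic. The
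arithmetic comes instead from the spaces $E_j$.

\begin{theo}\label{t:proj}
If the $d_j$ are independent, then for every $i$,
\[
g_i=\inf_{W\in\cW}\big(h_W+\ell_i(W)\big).
\]
\end{theo}

\begin{proof}
By lemma \ref{l:easy} only the lower bound on $g_i$ is needed. Let $U$ have
maximal dimension among the real invariant subspaces containing $U_i$ for which
\begin{equation}\label{e:max}
g_i\ge g_U+\sum_{j\le i}\chi_j\dim(U\cap E_j).
\end{equation}
The space $U_i$ itself is one of them. If $U=\R^n$, take $W=\R^n$. Otherwise a)
fails for $U$ by maximality, so b) holds.

Fix a large $K$. Consider the differences $z$ of two values of $A_N$ that give
the same value of $\fl{L^{KN}\pi A_N}$. Let $W_N$ be the span of the vectors
$M^lz$ with $0\le l<n$. By the Cayley--Hamilton theorem, $W_N\in\cW$. The class
of $A_N$ modulo $W_N$ is a function of $\fl{L^{KN}\pi A_N}$. So (\ref{e:sub}) and
b) give
\begin{equation}\label{e:WN}
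h_{W_N}\le g_U+o(1)\qquad(N\to\infty).
\end{equation}

We claim that if $K$ is large enough, then for all large $N$ and all $j$,
\begin{equation}\label{e:dims}
\dim(W_N\cap E_j)\le\dim(U\cap E_j).
\end{equation}
Let $P_j$ be the spectral projection onto $E_j$. Its entries are algebraic
numbers. It maps $W_N$ onto $W_N\cap E_j$ and $U$ onto $U\cap E_j$. The
generators $y=M^lz$ are integer vectors of length $O(e^{bN})$, with $b$
independent of $K$, and they lie within $O(\|L^{-1}\|^{KN})$ of $U$.

Suppose that (\ref{e:dims}) fails, and let $f=\dim(U\cap E_j)$. Then there are
generators $y_0,\dots,y_f$ such that the matrix $(P_jy_0,\dots,P_jy_f)$ has a
nonzero minor $\vartheta$ of order $f+1$. The columns lie within
$O(\|L^{-1}\|^{KN})$ of a space of dimension $f$. Hence
\[
|\vartheta|=O\big(e^{nbN}\|L^{-1}\|^{KN}\big).
\]
But $\vartheta$ lies in a fixed number field, it has bounded denominator, and all
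its conjugates are $O(e^{nbN})$. Taking its norm gives $|\vartheta|\ge e^{-b'N}$,
with $b'$ independent of $K$. For large $K$ this is a contradiction, and the
claim is proved.

By (\ref{e:max}), (\ref{e:WN}) and (\ref{e:dims}),
$\ h_{W_N}+\ell_i(W_N)\le g_i+o(1)$.
\end{proof}

\section{The Lower Bound for the Dimension}\label{s:lower}

We use the following special case of Feng's theorem
\cite[Theorems 1.2 and 1.3]{Fe2}, in which all maps have the linear part $M^{-1}$.

\begin{theo}[Feng]\label{t:feng}
Let $(d_j)_{j\in\Z}$ be stationary and ergodic with values in $R$. For
$0\le i\le s$ put $\eta_i=H(d_1\mid\past,\ x(d)\bmod U_i)$. Then the law of
$x(d)$ is exact dimensional, of dimension $\sum_{i=1}^s(\eta_{i-1}-\eta_i)/\chi_i$.
\end{theo}

By lemma \ref{l:g}, $g_i=\eta_0-\eta_i$. So for ergodic $\mu$, summation by parts
and lemma \ref{l:easy} give
\begin{equation}\label{e:LY}
\dim x_*\mu=\sum_{i=1}^s\omega_ig_i(\mu)\le\Phi(\mu).
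\end{equation}

The maximizing measure does not have independent digits in general. We compare it
with one that does, using Ornstein's coupling idea \cite{Or}. The point is that
the error is uniform in $W$.

\begin{prop}\label{p:lower}
If $\mu$ is ergodic and $I(\past;(d_j)_{j\ge1})<\infty$, then
$\dim x_*\mu=\Phi(\mu)$.
\end{prop}

\begin{proof}
Let $\cF_t$ be the $\sigma$-algebra generated by $(d_j)_{j>t}$, and let
$\cT=\bigcap_t\cF_t$. For a stationary sequence with finitely many values, the
future and past tails agree up to null sets \cite{RS}. In particular, $\cT$ is
measurable with respect to the past. By reverse martingale convergence,
\[
I(\past;\cF_t)\ \downarrow\ I(\past;\cT)=H(\cT)<\infty .
\]
So $\cT$ is atomic. By ergodicity it has a finite number $q$ of atoms, which the
shift permutes cyclically. Moreover
$I(\past;\cF_t\mid\cT)=I(\past;\cF_t)-H(\cT)\to0$.

Let $\mu_0$ be $\mu$ conditioned on one atom. It is invariant under $\sigma^q$,
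and under $\mu_0$ we have $\epsilon_t:=I(\past;\cF_t)\to0$. The measure $\mu$ is
the average of the $q$ shifts of $\mu_0$. A shift changes each of the entropies
$H(A_N\bmod W)$ and $H(\fl{\pi A_N})$ by $O(1)$. So the limits $h_W$ and $g_i$
exist for $\mu_0$ and are the same as for $\mu$.

Let $d$ have law $\mu_0$, and let $t$ and $k$ be multiples of $q$. Cut the
positive integers into periods, each consisting of a gap of $t$ places followed
by a block of $k$ places. All blocks of $d$ have the same law, and each has
mutual information at most $\epsilon_t$ with the earlier blocks. By Pinsker's
inequality, the conditional law of a block given the earlier ones is within
$\sqrt{\epsilon_t}$ of its law in total variation, on average. Successive optimal
couplings therefore produce a sequence $d'$ with independent, identically
distributed blocks, each of which differs from the corresponding block of $d$
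with probability at most $\sqrt{\epsilon_t}$. Fill the gaps of $d'$ with a fixed
digit.

To specify $d-d'$ in one period, give the digits of $d$ in the gap, say whether
the blocks differ, and give both blocks if they do. Hence
\[
H(A_N-A_N')\le\gamma N+O(1),\qquad
\gamma=\frac{t\ln m+\ln2}{k+t}+2\sqrt{\epsilon_t}\,\ln m .
\]
It follows that $g_i$, and every $h_W$, differ by at most $\gamma$ between $d$
and $d'$.

Theorem \ref{t:proj} applies to $d'$, with the matrix $M^{k+t}$ and one digit for
each period. By lemma \ref{l:power} this matrix has the same set $\cW$. The
quantities $g_i$, $h_W$ and $\ell_i$ are all multiplied by $k+t$. We conclude that
\[
g_i(\mu)\ge\inf_{W\in\cW}\big(h_W(\mu)+\ell_i(W)\big)-2\gamma .
\]
Let $k\to\infty$ and then $t\to\infty$, and use (\ref{e:LY}).
\end{proof}

\begin{proof}[Proof of theorem \ref{t:graph}]
Let $F$ be the flag of proposition \ref{p:flag}. By that proposition and
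proposition \ref{p:unique}, $\Phi$ has a unique maximizer $\mu$, and $\mu$
satisfies the hypotheses of proposition \ref{p:lower}. With proposition
\ref{p:upper} we obtain
\[
D=\dim x_*\mu\le\Hdim x(\Omega_\cC)\le\inf_{F'}\big(c(F')+P(F')\big)
\le c(F)+P(F)=D .
\]
By lemma \ref{l:Gk}, $P(F')=\lim G_k(F')/k$. By (\ref{e:LY}), any ergodic measure
of full dimension maximizes $\Phi$, and so it equals $\mu$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:main}]
Combine theorem \ref{t:graph} with proposition \ref{p:pieces}.
\end{proof}

\begin{proof}[Proof of corollary \ref{c:closed}]
We may assume (N). Note that $\sum_i\omega_i\ell_i(\R^n)=n$ and
$\ell_s(\R^n)=\ln m$. Taking $W=\R^n$ in (\ref{e:Phi}) gives, for any $M$,
\begin{equation}\label{e:top}
\Phi(\mu)\le n-\frac{\ln m-h(\mu)}{\chi_s}.
\end{equation}
Hence $\Hdim(\delta\Lambda\cap V)\le n-\ln(m/\lambda_V)/\chi_s$.

A ball in $V$ centered on $\delta\Lambda$ contains a small ball inside $\Lambda$
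and a translate of it outside $\Lambda$. Each segment joining corresponding
points meets $\delta\Lambda$. Projecting along these segments shows that
$\Hdim(\delta\Lambda\cap V)\ge n-1$. Therefore $\ln(m/\lambda_V)\le\chi_s$.

Choose a component $\cC$ seen in $V$ and an invariant measure $\mu$ on
$\Omega_\cC$ with $h(\mu)=\ln\lambda_V$. Let $W\in\cW$ with $W\ne\R^n$, and let
$i<s$. Lemma \ref{l:easy} gives $h_W(\mu)\ge h(\mu)-\ell_s(W)$, so
\[
h_W(\mu)+\ell_i(W)-\ell_i(\R^n)\ge-\ln(m/\lambda_V)
+\sum_{j>i}\chi_j\dim\big(E_j/(W\cap E_j)\big).
\]
The characteristic polynomial of $M$ on $\R^n/W$ is a nonconstant rational factor
of that of $M$. By hypothesis it has a root of modulus $m_+$. So the last sum is
at least $\chi_s$, and the right side is nonnegative. Thus $W=\R^n$ attains each
infimum in (\ref{e:Phi}), and (\ref{e:top}) is an equality for $\mu$. This proves
the formulas for the Hausdorff dimension.

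Finally, $\delta\Lambda$ is covered by $\lambda^ke^{o(k)}$ sets $\Lambda_w$ with
$|w|=k$. Each of them is covered by $(m_+^n/m)^ke^{o(k)}$ cubes of side
$m_+^{-k}$. So the upper box dimension is at most $n-\ln(m/\lambda)/\ln m_+$.
\end{proof}

\section{Some Examples}\label{s:examples}

\begin{exam}
Let $n=2$. Unless the eigenvalues are integers of different moduli, corollary
\ref{c:closed} applies and gives
\[
\Hdim\delta\Lambda=1+\frac{\ln(\lambda/m_-)}{\ln m_+}.
\]
In the remaining case $\cW=\{0,E_1,E_2,\R^2\}$. The infimum in (\ref{e:Phi}) is
attained at $E_2$, because $h_{E_2}\le\min\{h,\chi_1\}$. So
$\Phi=\omega_2h+\omega_1h_{E_2}$, which is the functional of Kenyon and Peres.
\end{exam}

The next example has complex eigenvalues and two different moduli.

\begin{exam}
Let
\[
M=\begin{pmatrix}0&0&-2\\1&0&-1\\0&1&-1\end{pmatrix},\qquad
R=\{(0,0,0),(1,0,0)\}.
\]
Then $\Hdim\delta\Lambda\approx2.537$. The bounds of theorem \ref{t:veerman} are
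approximately $2.28$ and $2.83$.
\end{exam}

\begin{proof}
The characteristic polynomial $z^3+z^2+z+2$ is irreducible, with
$m_+\approx1.3532$ and $m_-\approx1.2157$. The pair is regular and primitive, so
$\Lambda$ tiles by $\Z^3$ \cite{LW}. In lemma \ref{l:T} we may take for $\cE$ the
vectors
\[
\pm(1,0,0),\ \pm(0,1,0),\ \pm(0,0,1),\ \pm(1,1,1),\ \pm(1,1,0),\ \pm(0,1,1).
\]
After identifying opposite vectors, the matrix is
\[
\begin{pmatrix}
0&0&0&1&0&0\\2&0&0&0&0&0\\0&2&0&0&0&0\\0&0&1&0&1&0\\1&0&0&0&0&1\\0&0&0&0&2&0
\end{pmatrix}.
\]
Its characteristic polynomial is $z^6-2z^4-z^3-4z^2+8$, so
$\lambda\approx1.7387$. Now apply corollary \ref{c:closed}.
\end{proof}

For general $M$ the closed formula is only an upper bound.

\begin{exam}\label{x:product}
Let $M=\mathrm{diag}(4,5)$ and $R=\{0,2,3,5\}\times\{0,1,2,3,4\}$. Then
\[
\Hdim\delta\Lambda=1+\frac{\ln3}{\ln4}<2-\frac{\ln(m/\lambda)}{\ln m_+}.
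\]
\end{exam}

\begin{proof}
Here $\Lambda=\Lambda'\times[0,1]$, where $\Lambda'$ is the tile of
$(4,\{0,2,3,5\})$. For $\Lambda'$, lemma \ref{l:T} with $\cE=\{\pm1\}$ gives the
growth rate $3$, so $\delta\Lambda'$ has Hausdorff and box dimension $\ln3/\ln4$.
This gives the equality. Also $\lambda=15$ and $m=20$, and
$\ln(4/3)/\ln4>\ln(4/3)/\ln5$.
\end{proof}

Lastly, the finite graph is essential. Das and Simmons \cite{DS} found an
expanding repeller with no measure of full dimension, using several different
linear parts. For an arbitrary compact invariant set, one integer matrix is
enough.

\begin{exam}
There is a compact invariant set of an expanding endomorphism of $\R^4/\Z^4$ that
carries no ergodic measure of full Hausdorff dimension.
\end{exam}

\begin{proof}
Let $(B,R')$ be a standard pair with $0\in R'$, where $B$ has characteristic
polynomial $z^2-5z+5$. Put $M=B\oplus B$ and $R=R'\times R'$. Let $\Omega_q$
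consist of all shifts of the sequences that repeat the following pattern: $q$
digits from $R'\times\{0\}$, then $q$ digits from $\{0\}\times R'$, then the
digit $0$. This subshift is given by a strongly connected graph. Choosing the
phase and the free digits uniformly gives a measure of maximal entropy
$h=2q(\chi_1+\chi_2)/(2q+1)$.

A two-dimensional $W\in\cW$ meets one of the two factors $\R^2$ only in $0$.
Conditioning on the phase and on the digits of the other factor gives
$h_W\ge h/2$. For large $q$ we have $h/2>\chi_1$, so $W=\R^4$ attains the infimum
in (\ref{e:Phi}). By theorem \ref{t:graph} and (\ref{e:top}),
\[
\Hdim x(\Omega_q)=2+\frac{h-2\chi_1}{\chi_2}
\]
for large $q$, and the right side is an upper bound for all $q$. It increases
strictly to $3-\chi_1/\chi_2>2$.

Let $\Omega_\infty$ be the closure of $\bigcup_q\Omega_q$. Its image in the torus
is compact and invariant, and has dimension at least $3-\chi_1/\chi_2$. A
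sequence in $\Omega_\infty$ that lies in no $\Omega_q$ eventually takes all its
digits from $R'\times\{0\}$ or all from $\{0\}\times R'$. An ergodic measure on
the image lifts to one on $\Omega_\infty$. The lift is carried by some $\Omega_q$
or by sequences whose points lie in a plane. In both cases the dimension is less
than $3-\chi_1/\chi_2$.
\end{proof}

\end{document}
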